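\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\tX}{\tilde X}
\newcommand{\tW}{\tilde W}

\title{Erasing the loops of Brownian motion in three dimensions:\\ Existence and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the loops of a Brownian motion $B$ in $\R^3$ can be erased
chronologically in exactly one way. Almost surely, for every $T>0$, the trace
$B[0,T]$ contains a unique arc from $B_0$ to $B_T$ along which the time of last
visit
$$
z\longmapsto \max\{t\le T: B_t=z\}
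$$
is increasing. Uniqueness holds among all arcs, including those chosen with
knowledge of the whole path. The arc is the almost sure limit of the paths
obtained by erasing only long loops. It is also the limit of the loop-erasures of
simple random walks converging to $B$.

The proof exchanges the futures of two independent Brownian motions at a place
where they nearly meet. The only information on intersection exponents that it
needs is the inequality $\xi<1$.
\end{abstract}

\section{Introduction}

In dimensions two and three, much of the fine geometry of Brownian paths is
governed by intersection exponents. If $B$ and $B'$ are independent Brownian
motions with distinct starting points, then
$$
\P\bigl[B[0,t]\cap B'[0,t]=\emptyset\bigr]=t^{-\xi/2+o(1)},\qquad t\to\infty,
$$
and Lawler \cite{Lcut} showed that the cut points of a Brownian path have
dimension $2-\xi$. In the plane, Lawler, Schramm and Werner \cite{LSW1,LSW2}
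computed $\xi=5/4$ and many other exponents. Their tool was the stochastic
L\"owner evolution, which Schramm \cite{S} had introduced to describe the scaling
limit of loop-erased random walk. In three dimensions no such tool is available
and the value of $\xi$ is unknown, but Burdzy and Lawler \cite{BL} proved that
$\xi<1$.

A basic question has accompanied this theory since its beginning: can one erase
the loops of the Brownian path itself? There is no first loop to erase, and the
treatment of microscopic loops might decide which macroscopic loops disappear
(see \cite[\S1.2]{W}). It is asked in \cite{LSW04} whether, in a joint scaling
limit of a planar walk and its loop-erasure, the second is a function of the
first. Kozma \cite{K}, who constructed the scaling limit of loop-erased random
walk in three dimensions, also records this question.

Zhan \cite{Z} proved that planar Brownian motion has a loop-erasure. He left its
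uniqueness open, and expected that some deterministic algorithm produces it.
Sapozhnikov and Shiraishi \cite{SS} showed that Kozma's limit is a simple curve,
and that adding to it the loops of an independent loop soup gives the Brownian
trace. They describe the three-dimensional analogue of Zhan's theorem as out of
reach. Recently, Berestycki and Sauzedde \cite{BS} recovered planar Brownian
motion, as a parameterized path, from $SLE_2$ and a loop soup. Cai \cite{C} and
Cai, Li and Shiraishi \cite{CLS} characterized the law of the three-dimensional
limit by the property in \cite{SS}, and its inversion invariance is deduced in
\cite{CLS}. These results concern laws. Whether a given Brownian trajectory has a
unique loop-erasure is stated as an open problem in \cite[Remark 1.3]{CLS}.

\medbreak
We solve this problem in three dimensions.

\begin{theorem}\label{t.main}
Let $B$ be a Brownian motion in $\R^3$. Almost surely, for every $T>0$, there is
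exactly one arc $\gamma_T\subset B[0,T]$ from $B_0$ to $B_T$ along which the
function $z\mapsto\max\{t\le T:B_t=z\}$ is increasing.
\end{theorem}

For a lattice path with linear interpolation, the arc with this property is the
usual chronological loop-erasure. The competing arcs in Theorem~\ref{t.main} are
not assumed to be adapted, measurable or limits of lattice paths.

The arc can be computed. Fix $\eta>0$. Follow $B$ until the first time $a$ such
that $B_a$ is visited again during $[a+\eta,T]$. Wait at $B_a$ until the last
visit of $B[0,T]$ to this point, then resume following $B$, and repeat. Call the
resulting path $\gamma^\eta_T$.

\begin{theorem}\label{t.algo}
Almost surely, for every $T>0$ such that $B_T\notin B[0,T)$, the paths
$\gamma^\eta_T$ converge uniformly, as $\eta\to0$, to a parameterization of
$\gamma_T$.
\end{theorem}

The limit stays the same if short loops are also erased, according to any rule
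whatever (Theorem~\ref{t.full}). We also show that when simple random walks
converge to $B$, their loop-erasures converge to $\gamma_T$
(Theorem~\ref{t.lerw}). Thus Kozma's limit is the loop-erasure of Brownian motion
in the literal sense.

\medbreak
In Section~\ref{s.def}, we introduce weak erasures, whose existence is easy, and
reduce both theorems to a statement about how an independent Brownian motion hits
them. That statement is proved by contradiction. A certain weighted count of near
misses between two Brownian motions has expectation at most one
(Section~\ref{s.swap}), but would be infinite with positive probability if the
statement failed (Section~\ref{s.gates}). The short Section~\ref{s.lerw} deals
with loop-erased random walk.

Several ingredients have ancestors. Exchanging the futures of two paths at a
common point is the basis of Fomin's identity \cite{F}, and the symmetry between
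the two futures is used by Lyons, Peres and Schramm \cite{LPS}. The count of three
strands leaving a point of a loop-erased path is modelled on Lawler's third moment
estimate for loop-erased random walk (see \cite{Llerw}). Kozma \cite{K} used cut
points, together with $\xi<1$, to show that loop-erased paths can be hit.

It may help to say why this approach can reach arcs that depend on the future.
There could a priori be uncountably many loop-erasures, and no Markov property is
available for any one of them. We never select one. We only use the first time at
which a test path hits \emph{some} erasure and the last time up to which some
erasure \emph{escapes} it. Each is a single random time, however many erasures
there are, and the exchange of futures turns one into the other. Our constructions
use the room available around a path in $\R^3$, and we do not treat the planar
case.

\section{Weak erasures and their hitting property}\label{s.def}

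\subsection{The definition of loop-erasure and some basic properties}

A \textbf{path} is a continuous map $f:J\to\R^3$, where either
$J=[\alpha,\beta]$, or $J=[\alpha,\infty)$ and $|f(t)|\to\infty$. We use the same
symbol for a path and its trace, write $f[a,b]$ for a restriction, and $\oplus$
for concatenation. A \textbf{loop} of $f$ is an open interval $(a,b)$, with $a<b$
in $J$, such that $f(a)=f(b)$.

A \textbf{gap} of a closed set $E\subset J$ is a component of $J\setminus E$ with
both endpoints in $E$. A \textbf{track} of $f$ is a closed set $E\subset J$ that
contains $\alpha$ and whose gaps are all loops. It is \textbf{complete} if
$\sup E=\sup J$. For a track $E$, the function
$$
f_E(t):=f\bigl(\max(E\cap[\alpha,t])\bigr)
$$
is continuous. If complete tracks $E_n$ converge to $E$ in the Hausdorff topology
(of the compactified interval, when $J$ is unbounded), then each gap of $E$ is a
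limit of gaps of $E_n$. Hence $E$ is a complete track, and $f_{E_n}\to f_E$
locally uniformly.

We say that $E$ \textbf{respects} a time $a\in E$ if no loop of the form $(a,b)$
meets $E$. A \textbf{loop-erasure} of $f$ is a complete track that respects all of
its times.

This agrees with the formulation in Theorem~\ref{t.main}. Let $J=[0,T]$ and
$f(0)\ne f(T)$. If $E$ is a loop-erasure, two times in $E$ have the same image
exactly when they bound a gap, and the last visit to each point of $f(E)$ belongs
to $E$. So $f(E)$ is an arc along which the time of last visit increases, and $E$
is the closure of the set of these times together with $0$. Conversely, let
$\gamma$ be such an arc from $f(0)$ to $f(T)$, and let $\ell(x)$ be the time of
last visit to $\gamma(x)$. By continuity, $f(\ell(x\pm))=\gamma(x)$, and therefore
$\ell(x+)=\ell(x)$. The closure of $\{0\}\cup\ell[0,1]$ is then a loop-erasure,
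whose gaps are the nonempty intervals among $(0,\ell(0))$ and
$(\ell(x-),\ell(x))$.

\medbreak
An interior time $c$ of $J$ is a \textbf{cut time} of $f$ if it lies in the
closure of no loop. A track with times on both sides of a cut time contains it. We
call a time \textbf{pinned} if it is the initial time $\alpha$, or if it is a cut
time of the restriction of $f$ to some neighborhood of it.

A \textbf{weak erasure} of $f$ is a track, not necessarily complete, that respects
all of its pinned times. Given $Y\subset\R^3$, a track $E$ is \textbf{$Y$-free} if
$f(a)\notin Y$ for every pinned $a\in E$ with $a<\sup E$. The following facts are
immediate, and we use them without comment.
\begin{itemize}
\item If $E$ is a weak erasure of $f$, then $E\cap[\alpha,t]$ is a weak erasure of
$f$ and of $f[\alpha,t]$.
\item A $g$-free weak erasure of $f$ is a weak erasure of $f\oplus g$.
\item If $E$ is a weak erasure of $f$ with $\max E=a$, and $F$ is a weak erasure
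of the part of $f$ after time $a$, then $E\cup F$ is a weak erasure of $f$.
\end{itemize}

Call a sequence $(E_n)$ of complete tracks \textbf{exhaustive} if for every loop
$(a,b)$ and all large $n$, either $a\notin E_n$ or $E_n\cap(a,b)=\emptyset$. The
procedure described before Theorem~\ref{t.algo} makes sense for every path, since
the left endpoints of loops of length at least $\eta$ form a closed set. Removing
the open waiting intervals from $J$ leaves a complete track $E^\eta$. Any sequence
$(E^{\eta_n})$ with $\eta_n\to0$ is exhaustive.

\begin{lemma}\label{l.limit}
Suppose that $f$ has no triple points. Then every subsequential limit $E$ of an
exhaustive sequence is a complete weak erasure.
\end{lemma}

\begin{proof}
Let $a\in E$ be pinned and let $(a,b)$ be a loop. If $a$ is an endpoint of a gap
of $E$, this gap must be $(a,b)$, since there are no triple points. Otherwise,
either $a=\alpha$, or $E$ accumulates at $a$ from both sides. In the second case,
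for large $n$ in the subsequence, $E_n$ has times on both sides of $a$ within the
neighborhood in which $a$ is a cut time. So in both cases $a\in E_n$ for large
$n$. Then $E_n\cap(a,b)=\emptyset$ for large $n$, and $E\cap(a,b)=\emptyset$.
\end{proof}

Applying the lemma to the part of $f$ after time $\max E$ gives the following.

\begin{corollary}\label{c.extend}
If $f$ has no triple points, every bounded weak erasure $E$ extends to a complete
weak erasure by adding times larger than $\max E$.
\end{corollary}

The events below that involve erasures are built from Borel sets by quantifying
over a closed set of times. They are therefore universally measurable.

\subsection{Background on Brownian motion}

We use three known almost sure properties of Brownian motion in $\R^3$.
\begin{enumerate}
\item[(B1)] There are no triple points \cite{DEKT}. A fixed point or line segment
is not hit at any positive time (see \cite{MP}).
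\item[(B2)] The set of double points of one path, and the intersection of two
independent paths, have zero one-dimensional Hausdorff measure. Indeed, they are
$\sigma$-finite for the gauge $r(\log\log(1/r))^2$ \cite{LG}.
\item[(B3)] The image of the set of cut times of $B[0,1]$ has Hausdorff dimension
$2-\xi$ \cite{Lcut}, and $\xi<1$ \cite{BL}. This set is therefore not polar.
\end{enumerate}
(The usual definition of a cut time allows it to be the right endpoint of a loop.
Such loops are disjoint for distinct cut times, so the two definitions differ by a
countable set.)

By (B1), a Brownian trace misses all segments with rational endpoints. If a closed
set has this property, removing it from a domain leaves a connected dense subset,
because any two rational points of the domain are joined by a rational polygonal
path.

It follows that given $B[0,1]$ and $c<1$, the path $B[1,\infty)$ avoids $B[0,c]$
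with positive probability. By (B3), with positive probability the cut times of
$B[0,\infty)$ in $(0,1)$ have a nonpolar image. By scaling, they accumulate at $0$
with positive probability, and hence almost surely, since scaling is ergodic.
Using time reversal as well, we conclude that the cut times of $B[0,q]$ almost
surely accumulate at both $0$ and $q$.

\subsection{The hitting property}

The main step is the following statement. It says that a Brownian motion which
touches one weak erasure hits all the complete ones at pinned times.

\begin{prop}[Hitting property]\label{p.hit}
Let $G$ and $G'$ be independent Brownian motions in $\R^3$ with fixed finite
durations, whose starting points have densities. Almost surely, if $G'$ meets
$G(E')$ for some weak erasure $E'$ of $G$, then no complete weak erasure of $G$ is
$G'$-free.
\end{prop}

It implies the following theorem, which contains Theorems~\ref{t.main}
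and~\ref{t.algo}.

\begin{theorem}\label{t.full}
Almost surely, for every $T\in(0,\infty]$, the path $B[0,T]$ has exactly one
loop-erasure $E_T$. If $T=\infty$ or $B_T\notin B[0,T)$, then $E_T$ is the only
complete weak erasure, and every exhaustive sequence converges to $E_T$.
\end{theorem}

\noindent\textbf{Proof of Theorem \ref{t.full}} (assuming Proposition~\ref{p.hit}).
By absolute continuity and translation invariance, the conclusion of the
proposition holds almost surely for all the pairs $(B[0,q],B[q',q''])$ with
rational $0<q<q'<q''$. We claim that, for every $T$ and all weak erasures $E,E'$
of $B[0,T]$,
\begin{equation}\label{e.claim}
\text{no loop $(a,b)$ with $a\in E'$ and $b<T$ meets $E$.}
\end{equation}
Suppose that $t\in E\cap(a,b)$, and choose a rational $q\in(t,b)$. By (B1),
$B_b\notin B[t,q]$. So there are rationals $q<q'<b<q''<T$ such that
$Y:=B[q',q'']$ is disjoint from $B[t,q]$. The set $E'\cap[0,a]$ is a weak erasure
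of $B[0,q]$, and its image meets $Y$. Extend $E\cap[0,t]$ to a complete weak
erasure $F$ of $B[0,q]$. By the proposition, there is a pinned $a'\in F$ with
$B_{a'}\in Y$. Necessarily $a'<t$, so $a'\in E$. But then a loop starting at $a'$
contains $t\in E$, which is impossible. This proves \eqref{e.claim}.

Suppose that $T=\infty$ or $B_T\notin B[0,T)$, so that every loop has $b<T$. A
complete weak erasure exists by Lemma~\ref{l.limit}, and it is a loop-erasure by
\eqref{e.claim} with $E=E'$. Any two coincide, since each misses the gaps of the
other. The convergence follows from Lemma~\ref{l.limit}.

Otherwise there is exactly one loop of the form $(a,T)$. Let $E$ be a complete
weak erasure. By \eqref{e.claim}, $E$ is a loop-erasure if $a\notin E$, and
$(E\cap[0,a])\cup\{T\}$ is one if $a\in E$. Now let $E,E'$ be two loop-erasures.
Each misses those gaps of the other that end before $T$. If $(a,T)$ is a gap of
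$E'$, then $a$ lies in no gap of $E$, so $a\in E$ and $E\cap(a,T)=\emptyset$.
Hence $E\subset E'$, and $E=E'$ by symmetry.
\qed

\section{Exchanging futures}\label{s.swap}

\subsection{Statement}

From now on, $X$ and $W$ are independent Brownian motions on $[0,\infty)$, started
from two distinct fixed points. We think of $W$ as a test path for the weak
erasures of $X$.

\medbreak\noindent
\textbf{Nonrigorous argument.}
Near a point where $W$ meets $X$, three strands can cut an erasure of the past of
$X$: the future of $X$, the past of $W$ and the future of $W$. At the first point
where $W$ hits some erasure, only the future of $X$ may be the earliest to cut
one. At the last point up to which some erasure escapes $W$, either half of $W$
may be the earliest, but the future of $X$ may not. Exchanging the two futures
turns a point of the first kind into a point of the second kind at which the past
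of $W$ is never the earliest. If the proposition were false, the past of $W$ would
have a chance to be the earliest at every scale. Points of the second kind would
then be infinitely more likely than points of the first kind. But there is at most
one point of each kind.

An exchange at an exceptional point need not preserve Wiener measure. In the actual
proof, we exchange the futures at deterministic times and reconnect the paths with
Brownian bridges.

\medbreak
Given $s,u,h>0$, remove the time intervals $(s,s+h)$ from $X$ and $(u,u+h)$ from
$W$. Four paths remain:
$$
X^-=X[0,s],\quad X^+=X[s+h,\infty),\quad W^-=W[0,u],\quad W^+=W[u+h,\infty).
$$
Call this quadruple a \textbf{gate} if the following two conditions hold.
\begin{enumerate}
\item[(G1)] The image of every $X^+$-free weak erasure of $X^-$ is disjoint from
$W^-\cup W^+$.
\item[(G2)] $X^-$ has a complete weak erasure that is $X^+$-free.
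\end{enumerate}

Let $\phi,\psi:[0,h]\to\R^3$ be paths, with $\phi$ going from $X_s$ to $W_{u+h}$
and $\psi$ from $W_u$ to $X_{s+h}$. Call $(\phi,\psi)$ \textbf{successful} if
there are times $0<c_1<c_2<h/3$ and $2h/3<c_3<h$ with the following properties.
\begin{enumerate}
\item[(S1)] $s+c_1$, $s+c_2$ and $s+c_3$ are cut times of $X^-\oplus\phi$.
\item[(S2)] $\phi[0,c_3]$ is disjoint from $X^+\cup W^-\cup W^+$, and $\psi$ is
disjoint from $X^-$.
\item[(S3)] $\phi(c_3)\in\psi$. Moreover, if $\phi(t)=\psi(t')$ and $t\le c_3$,
then $(t,t')$ lies in $(c_1,c_2)\times(0,h/3)$ or in $(2h/3,h)^2$.
\item[(S4)] $\phi[c_1,c_2]$ has complete weak erasures $F^{\rm free}$ and
$F^{\rm hit}$ such that $F^{\rm free}$ is $\psi$-free and $\phi(F^{\rm hit})$
meets $\psi$.
\end{enumerate}
Thus $\psi$ first meets $\phi$ in a way that some erasure escapes, and later blocks
it at a cut time. Let $p_h$ be the heat kernel, and put
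$$
w(s,u,h):=\frac{p_h(X_s,W_{u+h})\,p_h(W_u,X_{s+h})}
{p_h(X_s,X_{s+h})\,p_h(W_u,W_{u+h})}\;
\P\bigl[(\phi,\psi)\text{ is successful}\bigr],
$$
where the probability is over independent Brownian bridges $\phi$ and $\psi$, with
the quadruple fixed. With $\mathcal H:=\{4^k:k\in\Z\}$, define
$$
\Sigma:=\sum_{h\in\mathcal H}h^{-2}\int_0^\infty\!\!\int_0^\infty
1_{\{(X^-,X^+,W^-,W^+)\text{ is a gate}\}}\,w(s,u,h)\,ds\,du .
$$
Proposition~\ref{p.hit} follows at once from the next two lemmas.

\begin{lemma}\label{l.upper}
$\E[\Sigma]\le1$.
\end{lemma}

\begin{lemma}\label{l.lower}
If Proposition~\ref{p.hit} is false, then $\P[\Sigma=\infty]>0$.
\end{lemma}

\subsection{Proof of Lemma \ref{l.upper}}

Let $(\tX,\tW)$ have the same law as $(X,W)$. For given $s,u,h$, decompose it as
\begin{equation}\label{e.decomp}
\tX=X^-\oplus\phi\oplus W^+,\qquad \tW=W^-\oplus\psi\oplus X^+,
\end{equation}
where $X^-$ has duration $s$, $W^-$ has duration $u$, and $\phi,\psi$ have duration
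$h$. In this subsection the six symbols denote these pieces of $\tX$ and $\tW$.
Let $H(s,u,h)$ be the event that the quadruple is a gate and $(\phi,\psi)$ is
successful.

Given the quadruple, $\phi$ and $\psi$ are independent bridges. By the Markov
property, the density of the law of this quadruple with respect to the law of the
quadruple cut out of $(X,W)$ is the ratio of heat kernels in the definition of
$w$. Hence
$$
\E[\Sigma]=\sum_{h\in\mathcal H}h^{-2}\iint\P[H(s,u,h)]\,ds\,du .
$$
It therefore suffices to prove the following deterministic statement, for paths
such that $\tX$ has no triple points: \emph{the events $H(s,u,h)$ occur for at
most one $h\in\mathcal H$, and then only for $(s,u)$ in a square of side $h$.}

Define
$$
\tau:=\sup\{\sup E: E\text{ is a $\tW$-free weak erasure of }\tX\}.
$$
If $\tau<\infty$, then $\tX_\tau\in\tW$. Indeed, suppose that $\tW$ misses
$\tX[\tau-\eta,\tau+\eta]$ for some $\eta>0$. Take a $\tW$-free weak erasure with
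maximum larger than $\tau-\eta$, extend it by Corollary~\ref{c.extend}, and stop it
at its first time in $[\tau+\eta,\infty)$. The result is $\tW$-free, contradicting
the definition of $\tau$. Let $\upsilon$ be the first time at which $\tW$ visits
$\tX_\tau$. The pair $(\tau,\upsilon)$ depends only on $(\tX,\tW)$.

Assume now that $H(s,u,h)$ occurs.

\medbreak\noindent\emph{Step 1: $\tau\le s+c_3$.}
Let $E$ be a $\tW$-free weak erasure of $\tX$ with $\sup E>s+c_3$. The time
$s+c_3$ is pinned and $\phi(c_3)\in\psi$, so $s+c_3$ lies in a gap $(a,b)$ of $E$.
By (S1) we have $b>s+h$, so $\tX_a\in W^+$. By (S2), $a<s$. Then $E\cap[0,a]$ is
an $X^+$-free weak erasure of $X^-$ whose image meets $W^+$. This contradicts
(G1).

\medbreak\noindent\emph{Step 2: two erasures that enter $\phi$.}
Let $F_0$ be given by (G2). By (G1) and (S2), its image is disjoint from
$W^-\cup W^+\cup\psi$. Let $a$ be the first time in $F_0$ with $\tX_a\in\phi$
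(the time $s$ has this property). Let $b$ be the last time with $\phi(b)=\tX_a$.
By (S1), $b<c_1$. The set
$$
(F_0\cap[0,a])\cup\{s+b\}
$$
is a weak erasure of $\tX$, because neither $\phi$ nor $W^+$ visits the image of
$F_0\cap[0,a)$, and $s+b$ is the last visit of $\tX$ to $\tX_a$.

By (S1) and (S2), no loop of $\tX$ that starts in $[s,s+c_3]$ contains any of the
times $s+c_i$. We can therefore extend this weak erasure up to $s+c_1$, append
either $s+F^{\rm free}$ or $s+F^{\rm hit}$, and extend again up to $s+c_3$. Call
the resulting weak erasures of $\tX$ respectively $E^{\rm free}$ and
$E^{\rm hit}$. By the choice of $F_0$, (S2) and (S3), for both of them:
\begin{equation}\label{e.both}
\text{no pinned time before $s+2h/3$ is mapped into $W^-\cup X^+\cup\psi[h/3,h]$.}
\end{equation}
For $E^{\rm free}$, by (S3) and (S4), no such time is mapped into $\psi$ either.
Stopping $E^{\rm free}$ at its first time in $[s+2h/3,\infty)$ thus gives a
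$\tW$-free weak erasure. So $\tau\ge s+2h/3$.

By Step 1, $\tX_\tau\in\phi[2h/3,c_3]$. By (S2) and (S3), $\tW$ can visit this
point only during $[u+2h/3,u+h]$. We have shown that
\begin{equation}\label{e.locate}
(\tau,\upsilon)\in[s+2h/3,s+h]\times[u+2h/3,u+h].
\end{equation}
For fixed $h$, this confines $(s,u)$ to a square of side $h$.

\medbreak\noindent\emph{Step 3: the scale is unique.}
Suppose that $H(s',u',h')$ also occurs, with $h'\le h/4$. Applying
\eqref{e.locate} to both triples gives $s'>s+h/3$ and $u'>u+h/3$. By (S3) and
(S4), there is a time $t\in E^{\rm hit}$ with $t<s+h/3$ and
$\tX_t\in\psi[0,h/3]$. The set $F:=E^{\rm hit}\cap[0,t]$ is a weak erasure of
$\tX[0,s']$. By \eqref{e.both}, it is $\tW[u'+h',\infty)$-free. Yet its image
meets $\tW[0,u']$. This contradicts (G1) for the decomposition \eqref{e.decomp}
associated with $(s',u',h')$, and the lemma follows.
\qed

\section{Gates at many scales}\label{s.gates}

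In this section we assume that Proposition~\ref{p.hit} is false, and prove
Lemma~\ref{l.lower}. We will find gates at infinitely many scales around the first
point where $W$ hits a weak erasure of $X$. This point is exceptional, so the
geometric estimates must hold around all points at once.

\subsection{Construction of successful bridges}

\begin{lemma}\label{l.bridge}
Let $\Omega\subset\R^3$ be a domain. Suppose that the paths $X^\pm,W^\pm$ miss all
segments in $\Omega$ with rational endpoints. Suppose also that each of the points
$X_s,X_{s+h},W_u,W_{u+h}$ lies in $\Omega$ and on only one of these four paths.
Then with positive probability the bridges $(\phi,\psi)$ are successful and stay
in $\Omega$.
\end{lemma}

\begin{proof}
Let $(G,G')$ be a pair for which the conclusion of Proposition~\ref{p.hit} fails
with positive probability. Almost surely $G'$ misses the two endpoints of $G$, and
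the cut times of $G$ accumulate at both ends. So $G$ has cut times $c_1<c_2$ such
that it meets $G'$ only at times in $(c_1,c_2)$. Every complete weak erasure of
$G$ contains $c_1$ and $c_2$, and restricts to a complete weak erasure of
$G[c_1,c_2]$. By Corollary~\ref{c.extend}, with positive probability $G[c_1,c_2]$
has one complete weak erasure that is $G'$-free and another whose image meets
$G'$. Call such a pair $(G,G')$ \emph{ambiguous}.

Call a pair $(K,K')$ \emph{blocking} if $K'$ visits $K(c_3)$ for some cut time
$c_3$ of $K$. By (B3), two independent Brownian paths are blocking with positive
probability. Both notions are invariant under translations and Brownian scaling.

Choose disjoint balls $D_1,D_2\subset\Omega$ that miss $X^\pm$ and $W^\pm$. On
disjoint closed subintervals of $(0,h)$, the pieces of a bridge have a law
equivalent to that of independent Brownian motions with Gaussian starting points.
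By scaling, we can therefore choose short time intervals so that the following has
positive probability. Pieces $G$ of $\phi$ and $G'$ of $\psi$, with times in
$(0,h/3)$, form an ambiguous pair inside $D_1$. Pieces $K$ of $\phi$ and $K'$ of
$\psi$, with times in $(2h/3,h)$, form a blocking pair inside $D_2$. Condition on
these four pieces. Almost surely they miss all rational segments, and no endpoint
of one lies on another.

What remains of $\phi$ and $\psi$ is six independent bridges. Each of their twelve
endpoints lies on exactly one of the eight paths $X^\pm,W^\pm,G,G',K,K'$. Surround
these endpoints by disjoint closed balls in $\Omega$, each meeting only the path
to which its center belongs. We take them so small that the balls at the start and
end of $G$ meet $G$ only before $c_1$ and only after $c_2$, respectively.
Similarly, the balls at the start and end of $K$ meet $K$ only before $c_3$ and
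only after $c_3$.

For each of the six bridges, join its two balls by a polygonal arc in $\Omega$
that avoids the eight paths, the other balls and the arcs already chosen. This is
possible because removing all these sets leaves $\Omega$ connected. Thicken the
arcs slightly. With positive probability, each bridge stays in the union of its
two balls and its thickened arc. Then (S1)--(S4) hold by construction.
\end{proof}

\subsection{Good annuli}

Let $r\in\{2^k:k\in\Z\}$, and let $A=A(z,r):=\{x:r<|x-z|<2r\}$. Suppose that $X$
and $W$ start outside $A^+:=\{x:r/2<|x-z|<4r\}$. A \textbf{passage} of a path
starts when it hits $\overline A$ and ends when it next leaves $A^+$; the next
passage starts at the next hit of $\overline A$. The \textbf{configuration} of $A$
is the ordered list of the passages of $X$ together with that of $W$. It records
all visits to $\overline A$.

A \textbf{site} consists of times $t_0<t_1<t_2<t_3$ and a number $h\in\mathcal H$
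such that $X[t_0,t_3+h]\subset A$ and
\begin{equation}\label{e.site}
\begin{gathered}
X[t_0,t_3]\cap W=\emptyset,\qquad X[t_2,t_3+h]\cap X[0,t_0]=\emptyset,\\
X[t_1,t_3]\cap X[t_2+h,\infty)=\emptyset .
\end{gathered}
\end{equation}
Its \textbf{weight} is
$$
h^{-2}\int_{t_2}^{t_3}\!\int 1_{\{W[u,u+h]\subset A\}}\,w_A(s,u,h)\,du\,ds,
$$
where $w_A\le w$ is defined like $w$, but counts only bridges that stay in $A$.
The site \textbf{covers} a point $x\in X\cap\overline A$ if all visits of $X$ to
$x$ occur during $(t_1,t_2)$.

Say that $A$ is \textbf{$y$-good} if $W$ has no passage, or if every continuum in
$X\cap\overline A$ that joins the two boundary spheres contains a point covered by
a site of weight at least $y$. Sites and weights depend only on the configuration,
with each passage carrying its own clock. Goodness is invariant under translations
and under scaling by powers of $2$.

Let $\nu$ be the law of a Brownian motion started uniformly on $\partial A$ and
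stopped on leaving $A^+$.

\begin{lemma}\label{l.good}
For every $N$ and $\eps>0$, there is $y>0$ such that a configuration made of at
most $N$ independent passages with law $\nu$ is $y$-good with probability at least
$1-\eps$.
\end{lemma}

\begin{proof}
It suffices to show that such a configuration, with at least one passage of $W$,
is almost surely $y$-good for some $y>0$. By (B1), Fubini's theorem and
Lemma~\ref{l.bridge}, almost surely $w_A(s,u,h)>0$ for all $h\in\mathcal H$ and
almost all $(s,u)$ such that $X[s,s+h]$ and $W[u,u+h]$ lie in $A$.

A continuum joining the two spheres has positive length in $A$. By (B2), it
contains a point $x\in A$ that $X$ visits exactly once, at a time $t$, and that
$W$ does not visit. Choose $t_0<t$ so that, for some $t'>t$, the piece $X[t_0,t']$
lies in $A$ and misses $W$. Next choose $h\in\mathcal H$ so small that $t+2h<t'$,
that $X[t,t+2h]$ misses $X[0,t_0]$, and that $W[u,u+h]\subset A$ for some $u$.
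Finally choose $t_1<t<t_2<t_3$ so close to $t$ that $X[t_1,t_3]$ misses
$X[t+h,\infty)$. This gives a site of positive weight that covers $x$.

The points covered by a site form a relatively open subset of $X\cap\overline A$.
The continua in $X\cap\overline A$ joining the two spheres form a compact family
in the Hausdorff metric. So finitely many sites of positive weight serve for all
of them. (They can be taken with rational times in the clocks of the passages.)
\end{proof}

Put $r_i:=8^{-i}$, so that the regions $A^+(z,r_i)$ are disjoint for distinct $i$.

\begin{lemma}\label{l.many}
There are $y>0$ and $C<\infty$ with the following property. If $z$ is at distance
at least $4r_m$ from $X_0$ and $W_0$, then for every $n\ge1$,
$$
\P\bigl[A(z,r_i)\text{ is $y$-good for fewer than $n/2$ indices }
i\in[m,m+n)\bigr]\le C\,8^{-4n}.
$$
\end{lemma}

\begin{proof}
List the passages of $X$ through these $n$ annuli in chronological order, and do
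the same for $W$. The function $g(x)=|x-z|^{-1/2}$ is strictly superharmonic away
from $z$. By scaling, there is a constant $\theta<1$ such that each passage
multiplies the expected value of $g$ by at most $\theta$. Also, $g\ge g(X_0)$ on
all the annuli. Therefore $X$ makes more than $k$ passages with probability at
most $\theta^k$, and so does $W$. Fix an integer $N$ with $\theta^N\le8^{-4}$. We
may then assume that each path makes at most $Nn$ passages.

In that case, at most $n/4$ annuli have more than $8N$ passages. So on the event
in the lemma, at least $n/4$ annuli have at most $8N$ passages and are not
$y$-good.

Successive passages of a path have indices that differ by at most one. Hence there
are at most $9^{Nn+1}$ possibilities for the two sequences of indices. At the
start, and at the end of each passage, the path is outside all the regions
$A^+(z,r_i)$. From such a point, the hitting distribution of
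$\overline{A(z,r_i)}$ is at most $C_0$ times the uniform distribution on its
boundary, for an absolute constant $C_0\ge1$. By the strong Markov property, on
the event that the sequences of indices are given ones, the joint law of the
passages is at most $C_0^{2Nn}$ times the product of the corresponding laws $\nu$.

Let $y$ be given by Lemma~\ref{l.good} for $8N$ and $\eps$. Summing over the
sequences and over the set of bad annuli bounds the remaining probability by
$$
9^{Nn+1}\,C_0^{2Nn}\,2^n\,\eps^{n/4}.
$$
This is at most $9\cdot8^{-4n}$ if $\eps$ is small enough.
\end{proof}

\subsection{Proof of Lemma \ref{l.lower}}

Call a time \textbf{possible} if it belongs to some weak erasure of $X$, and put
$$
\sigma:=\inf\{t: t\text{ is possible and }X_t\in W\}.
$$
Cut times of $X$ are possible, and with positive probability their image is not
polar. Hence $\P[\sigma<\infty]>0$. On this event $X_\sigma\in X\cap W$, so almost
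surely $X_\sigma\notin\{X_0,W_0\}$. Choose a compact set $Q$, containing neither
$X_0$ nor $W_0$, such that $\sigma<\infty$ and $X_\sigma\in Q$ with positive
probability. Fix $m$ so that $Q$ is at distance at least $5r_m$ from $X_0$ and
$W_0$.

The set $Q$ has an $r_{m+n}$-net with $O(8^{3n})$ points. By Lemma~\ref{l.many}
and the Borel--Cantelli lemma, almost surely for all large $n$, every point $z$ of
the net has at least $n/2$ indices $i\in[m,m+n)$ for which $A(z,r_i)$ is $y$-good.
Suppose that $X_\sigma\in Q$, take such an $n$, and let $z$ be a point of the net
with $|z-X_\sigma|\le r_{m+n}$. Choose a possible time $\sigma'\ge\sigma$ so close
to $\sigma$ that $X[\sigma,\sigma']$ stays within $2r_{m+n}$ of $z$. Let $E$ be a
weak erasure of $X$ with $\max E=\sigma'$.

Let $A=A(z,r_i)$ be one of the good annuli. Both $W$ and the curve $X_E$ cross it.
So there is a site of weight at least $y$, and a time $t\in E\cap(t_1,t_2)$. Since
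$X[t,t_3]\subset A$, while $X[\sigma,\sigma']$ misses $A$, we have $t_3<\sigma$.
We claim that for every $s\in(t_2,t_3)$ and every $u$, the quadruple associated
with $(s,u,h)$ is a gate.

To check (G1), let $F$ be an $X^+$-free weak erasure of $X^-$, and suppose that
$a\in F$ and $X_a\in W$. The first condition in \eqref{e.site} gives $a<t_0$. The
second shows that $X[s,s+h]$ misses $X[0,a]$. Hence $F\cap[0,a]$ is a weak erasure
of the whole path $X$. Then $a$ is possible and $a<\sigma$, a contradiction.

To check (G2), note that $E\cap[0,t]$ is $X^+$-free. Indeed, a loop from one of
its pinned times before $t$ to a time after $s+h$ would contain $t\in E$. Extend
$E\cap[0,t]$ to a complete weak erasure of $X^-$. The extension is still
$X^+$-free, because $X[t,s]$ misses $X^+$ by the third condition in
\eqref{e.site}.

Each good annulus thus contributes at least $y$ to $\Sigma$. Distinct annuli
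contribute through disjoint sets of times $s$, since $X_s\in A$. Therefore
$\Sigma\ge yn/2$ for all large $n$. This proves Lemma~\ref{l.lower}, and with it
Proposition~\ref{p.hit} and Theorems~\ref{t.main}, \ref{t.algo} and~\ref{t.full}.
\qed

\section{Loop-erased random walk}\label{s.lerw}

Let $S^n$ be a simple random walk on $n^{-1}\Z^3$ started at $0$, with time step
$1/(3n^2)$ and linear interpolation. Couple these walks with $B$ in any way such
that $S^n\to B$ locally uniformly in probability. Let $T$ be a finite positive
random time such that $B_T\notin B[0,T)$ almost surely, and let $T_n$ be step
times of $S^n$ that converge to $T$ in probability. For example, these can be the
exit times of a ball or a polyhedron. Let $E_n$ be the set of times in $[0,T_n]$
that are not inside a loop removed by the chronological loop-erasure of
$S^n[0,T_n]$.

\begin{theorem}\label{t.lerw}
$E_n\to E_T$ in probability. Consequently, the loop-erased walks $S^n_{E_n}$
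converge uniformly in probability to the parameterization $B_{E_T}$ of
$\gamma_T$.
\end{theorem}

We need the following estimate of Sapozhnikov and Shiraishi
\cite[Lemma 3.3]{SS}, stated for a simple random walk $S$ on $\Z^3$ started at
$0$. For every $k\ge1$ there are $\kappa>0$ and $C<\infty$ such that, for $R>r>1$
and $v\in\Z^3$ with $|v|>R$, the following holds outside an event of probability
$C(r/R)^k$. Suppose that the loop-erasure of some initial segment of $S$ enters
the ball of radius $r$ about $v$, and stop it at its first entrance. Then an
independent walk from $v$ reaches distance $R$ without hitting the part of the
stopped path between radii $r$ and $R$ with probability at most $(r/R)^\kappa$.

\begin{proof}
Fix rationals $0<p<q$ and $\rho>0$. Let $\Gamma_n$ consist of those vertices of
the loop-erasure of $S^n[0,q]$ (with $q$ rounded to a step time) that it reaches
by time $p$, in the clock of $S^n$. Let $\sigma_n$ be the first step time after
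$q$ at which $S^n$ is within $\eps$ of $\Gamma_n\cap\{\rho\le|x|\le1/\rho\}$. We
claim that
\begin{equation}\label{e.near}
\lim_{\eps\to0}\limsup_{n\to\infty}
\P\bigl[\sigma_n<\infty,\ S^n[\sigma_n,\sigma_n+\rho]\cap\Gamma_n=\emptyset\bigr]=0 .
\end{equation}
Apply the estimate with $k=8$, $r=10\eps n$ and $R=\sqrt\eps\,n$, at the
$O(\eps^{-3})$ points $v$ of an $\eps n$-net of
$\{\rho n/2\le|x|\le2n/\rho\}$. The exceptional events have total probability
$O(\eps)$. By Harnack's inequality, the bound on the avoidance probability holds,
up to a constant, for walks started within $r/2$ of $v$. The strong Markov
property at $\sigma_n$ now gives \eqref{e.near}, since the time needed to move a
distance $2\sqrt\eps$ tends to zero in probability.

Take a subsequential limit in law $(B,T,E)$ of $(S^n,T_n,E_n)$, and realize the
convergence almost surely. Then $E$ is a complete track of $B[0,T]$. Suppose that
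a loop $(a,b)$ with $a\in E$ contains a time $t\in E$. We have $B_a\neq0$ and
$b<T$. Choose rationals $a<p<t<q<b$ and a rational $\rho<T-b$ with
$\rho<|B_a|<1/\rho$. For large $n$, $E_n$ has a time close to $t$. Hence
$\Gamma_n$ is an initial part of the final loop-erased walk, and it is not visited
during $[q,T_n]$. On the other hand, $\Gamma_n$ contains points converging to
$B_a=B_b$. So for every $\eps>0$, the event in \eqref{e.near} occurs for all large
$n$. By Fatou's lemma, this has probability zero.

Thus $E$ is a loop-erasure, and $E=E_T$ by Theorem~\ref{t.full}. Since $E_T$ is a
function of $(B,T)$, the convergence holds in probability in the original
coupling.
\end{proof}

\noindent\textbf{Remark.}
The set $E_T$ depends only on which pairs of times have the same image under $B$.
Loop-erasure therefore commutes with every homeomorphism of $\R^3$ and every time
change. A M\"obius map that is finite on the closure of a bounded domain sends
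Brownian motion in that domain, conditioned on its exit point, to a time change of
the corresponding process in the image domain. So the law of the loop-erasure,
given its endpoint, is M\"obius invariant. This gives a pathwise explanation of
the invariance properties found in \cite{K} and \cite{CLS}.

\end{document}
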